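# Exponential convergence of space–time *hp*-FEM for the Navier–Stokes equations in polygons and polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a space–time $hp$ finite element method for the time-dependent incompressible Navier–Stokes equations converges in the energy norm at the rate $\exp(-bN^{1/(2d+2)})$, where $N$ is the total number of unknowns. The domain is any Lipschitz polygon or polyhedron, and the force is analytic and need not satisfy compatibility conditions. In two dimensions the result holds for every viscosity and every final time. In three dimensions it holds as long as the solution is strong. The same rate holds for nonautonomous linear parabolic equations in polytopes of any dimension. The proof derives anisotropic weighted analytic regularity from holomorphic dependence of the solution on deformations that map the domain onto itself. It also gives such regularity for all steady Navier–Stokes flows with analytic force in polyhedra.

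## 1. Introduction

### 1.1 Previous results

Solutions of parabolic problems in polyhedra have a start-up singularity, boundary layers, and edge and vertex singularities. The purpose of $hp$ methods is to converge exponentially in spite of these.

*Linear parabolic equations.* Exponential convergence in time goes back to Schötzau and Schwab [SS1]. For autonomous self-adjoint problems with $d\le2$, Perugia, Schwab and Zank [PSZ] proved the space–time error bound $e^{-b\sqrt{N_t}}+N_x^{-2/d}$, with $N_t$ temporal and $N_x$ spatial unknowns. They need only finite spatial regularity of the data, and their rate is algebraic in the total number of unknowns. For analytic data, Melenk and Rieder [MR1, MR2] obtained exponential convergence in both variables, again for autonomous self-adjoint problems with $d\le2$. The spatial approximation theory needed for polygons is due to Banjai, Melenk and Schwab [BMS].

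*Linear stationary equations in three dimensions.* Weighted analytic regularity for elliptic systems is due to Costabel, Dauge and Nicaise [CDN]; see [SS2] for exponential convergence. Estimates with additional weights at the faces were proved for the fractional Laplacian in [FMMS]. The corresponding approximation theorem was recently proved for the cube [BFMMS], with general polyhedra left to future work.

*Nonlinear equations.* Weighted analytic regularity and exponential convergence are known for the *stationary, two-dimensional* Navier–Stokes equations with small data [MS, HMS, SMS]. They are also known for certain semilinear elliptic equations in polygons [HHSW]. Marcati and Schwab [MS] name the extension to polyhedra as a further problem.

We know of no weighted analytic regularity theorem, and no exponential error bound, for the time-dependent Navier–Stokes equations in a domain with corners or for the stationary equations in a polyhedron. This paper proves both.

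### 1.2 The problems

Let $\Omega\subset\mathbb R^d$ be a bounded connected Lipschitz polytope. It need not be convex or simply connected. Its facets span hyperplanes $\{\ell_j=0\}$, $1\le j\le m$, where $\ell_j$ is affine and $|\nabla\ell_j|=1$. We scale so that $\operatorname{diam}\Omega\le1$ and put $\delta(x)=\operatorname{dist}(x,\partial\Omega)$.

Data are called *analytic* if they are real-analytic in a neighbourhood of $\overline\Omega$ or of $[0,T]\times\overline\Omega$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2(\Omega)$ norm and pairing, and $\|v\|_V=\|\nabla v\|$. The positive constants $C$ and $b$ may change from line to line.

**Problem (NS).** Let $d\in\{2,3\}$, let $\nu>0$, and let $f$ be analytic. Consider
$$\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla\mathsf p=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0 .$$
Here $V=\{v\in H^1_0(\Omega)^d:\operatorname{div}v=0\}$, $H$ is the closure of $V$ in $L^2$, and $\mathbb P$ is the orthogonal projection onto $H$. We allow two kinds of initial data.

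- **(I)** $u_0\in V$ is a steady Stokes or Navier–Stokes flow for some analytic force, unrelated to $f$. This includes $u_0=0$ and every analytic $u_0\in V$.
- **(II)** $d=2$ and $u_0=\mathbb Pg$ for an arbitrary analytic field $g$. Such $u_0$ may violate the no-slip condition.

For $d=2$, $u$ is the unique Leray–Hopf solution. For $d=3$ we assume that the solution is strong, that is, $u\in L^\infty(0,T;V)$. This holds, for example, for small $T$ or small data.

**Problem (L).** Let $d\ge1$, $V=H^1_0(\Omega)$ and $H=L^2(\Omega)$. Consider
$$\partial_tu-\operatorname{div}(\mathsf a(t,x)\nabla u)+\mathsf b(t,x)\cdot\nabla u+\mathsf c(t,x)u=f,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0 .$$
The data $\mathsf a,\mathsf b,\mathsf c,f,u_0$ are analytic and $\mathsf a$ is uniformly positive definite. No compatibility is assumed.

We write both problems as $u'+\mathcal N(t,u)=f$ in $V'$.

### 1.3 The method

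Put $\mathcal Z_L=\{0\}\cup\{\pm2^{-k}:0\le k\le L\}$. Cut $\Omega$ by all the hyperplanes $\{\ell_j=a\}$ with $a\in\mathcal Z_L$. This gives nested meshes $\mathcal M_L$ of $O(L^d)$ convex cells. Define
$$V_p=\{v\in V:\ v\text{ is a polynomial of degree}\le p\text{ on each cell of }\mathcal M_p\}.$$

The time nodes $0=t_0<t_1<\dots$ are the points $2^{-k}T$ and $kT/p$, $0\le k\le p$. Let $Q_n$ be the $(p+1)$-point Gauss–Radau rule on $I_n=(t_{n-1},t_n)$ that includes the left endpoint. It has positive weights and is exact up to degree $2p$.

The method is discontinuous Galerkin time stepping with this quadrature. Set $U_0^-=u_0$. On each $I_n$, find a $V_p$-valued polynomial $U$ of degree $\le p$ such that
$$Q_n\big[\langle U'+\mathcal N(t,U)-f,\,v\rangle\big]+(U^+_{n-1}-U^-_{n-1},\,v^+_{n-1})=0\tag{1.1}$$
for all such polynomials $v$. The superscripts denote one-sided limits. The total number of unknowns is $N\le Cp^{2d+2}$. The method has no parameter other than $p$.

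### 1.4 New results

**Theorem 1 (exponential convergence).** For (NS) and for (L) there are $p_0,b,b',C>0$ with the following property. For $p\ge p_0$ the scheme (1.1) has a solution, and every solution satisfies
$$\|u-U\|_{L^\infty(0,T;L^2)}+\|u-U\|_{L^2(0,T;H^1)}\le Ce^{-bp}\le C\exp\big(-b'N^{1/(2d+2)}\big).$$

The bound $Ce^{-bp}$ holds, with the same proof, if $V_p$ is replaced by any larger finite-dimensional subspace of $V$. It therefore covers Scott–Vogelius elements on any triangulation that refines $\mathcal M_p$, with no inf–sup or shape-regularity assumption. The barycentric subdivision of $\mathcal M_p$ still has $O(p^d)$ simplices, because an arrangement of $n$ hyperplanes has at most $(2n)^d$ complete flags.

To state the regularity, partition $\partial\Omega$ into finitely many *strata* $S$ such that:

- each $S$ is a connected, relatively open subset of an intersection of some of the hyperplanes $\{\ell_j=0\}$;
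- $\overline S\setminus S$ is covered by strata of lower dimension.

For a polygon or polyhedron, take the vertices, open edges and open faces. In general one can take the faces of the hyperplane arrangement that lie in $\partial\Omega$. Let $\xi_S^\perp$ be the component of $\xi\in\mathbb C^d$ orthogonal to $S$, and define
$$|\xi|_x=\max_S\frac{|\xi^\perp_S|}{\operatorname{dist}(x,S)},\qquad x\in\Omega .$$
Since there is at least one vertex, $|\xi|\le|\xi|_x\le|\xi|/\delta(x)$. This norm encodes the usual anisotropic weights. For example, a derivative along an edge is not penalized by closeness to that edge.

**Theorem 2 (space–time weighted analyticity).** For (NS) and for (L) there is $C$ such that, for all $k,n\ge0$, $0<t\le T$, $x\in\Omega$ and $\xi_1,\dots,\xi_n\in\mathbb R^d$,
$$\big|\partial_t^k\partial_{\xi_1}\cdots\partial_{\xi_n}u(t,x)\big|\le C^{1+k+n}\,k!\,n!\;t^{-k-1/2}\,\delta(x)^{1-d/2}\prod_{i=1}^n|\xi_i|_x .$$

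**Theorem 3 (steady flows).** Let $d\in\{2,3\}$, and let $v\in V$ be any weak solution of the steady Navier–Stokes equations with an analytic force of any size. Then
$$|\partial_{\xi_1}\cdots\partial_{\xi_n}v(x)|\le C^{1+n}n!\,\delta(x)^{1-d/2}\prod_i|\xi_i|_x,\qquad \operatorname{dist}_V(v,V_p)\le Ce^{-bp}.$$
Under the usual small-data condition, the Galerkin solutions in $V_p$ converge at this rate.

The constants depend on the domain and the data, including $\nu$ and $T$, and we do not quantify this dependence. We do not claim that the exponents are optimal. In particular, steady problems should need no refinement towards the faces.

### 1.5 Ideas and standard tools

Deform $\Omega$ onto itself by a vector field tangent to all strata. The pulled-back solution depends holomorphically on the field, in a ball whose radius is measured in a norm that scales like the Lipschitz norm. Every translation $\xi$ near $x$ extends to such a field of size $O(|\xi|_x)$. Cauchy's estimates then give all the weighted bounds at once, with no analysis of corner or edge asymptotics.

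Proving analyticity by introducing parameters is a known device [An, EPS]. Shape holomorphy of steady flows through the Piola transform is due to Cohen, Schwab and Zech [CSZ]. The new point is that these ideas can be made uniform up to every stratum of a polytope. We also use mild solutions [FK], partitions of unity [MB], a cut-off at the boundary as in [BFMMS], and weighted test functions in the spirit of [AM].

We cite four facts. In the first three, $\Omega$ is a bounded Lipschitz domain.

- **(F1)** [Gr, Mc] Let $s>0$ and $s-\frac12\notin\mathbb Z$. Then $H_0^s(\Omega)$ consists of the $H^s(\mathbb R^d)$ functions supported in $\overline\Omega$, and these spaces interpolate. Hardy's inequality $\|\delta^{i-s}D^ig\|\le C\|g\|_{H^s}$ holds on $H^s_0$ for $0\le i\le s$. For $0<s<\frac12$ we have $H_0^s=H^s$ and $H_0^{1+s}=H^{1+s}\cap H^1_0$.
- **(F2)** [JK, MW] For $d=2,3$ and $0<s<\frac12$, the Dirichlet solution operators of the Laplace and Stokes equations map $H^{s-1}$ boundedly into $H^{1+s}$.
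- **(F3)** [CM, Theorem 1.1] Consider differential forms supported in $\overline\Omega$. The closed forms of class $H^s$ are the direct sum of the differentials of forms of class $H^{s+1}$ and a finite-dimensional space of smooth forms that does not depend on $s$.
- **(F4)** (Bernstein–Walsh; see [Le].) Let $\mathcal K\subset\mathbb C^d$ be compact and convex, and let $\mathcal U\supset\mathcal K$ be open. There are $C,b>0$ such that every bounded holomorphic $g$ on $\mathcal U$ is, on $\mathcal K$, within $Ce^{-bn}\sup_{\mathcal U}|g|$ of a polynomial of degree $\le n$.

Basic facts about weak solutions of (NS) are in [Te].

## 2. Deformations of a polytope

Let $\Theta$ be the space of fields $\theta\in C_c^\infty(\mathbb R^d;\mathbb C^d)$ such that $\theta(y)^\perp_S=0$ for every stratum $S$ and every $y\in S$. Its norm is
$$\|\theta\|_\Theta=\|\theta\|_\infty+\|D\theta\|_\infty+\|\delta D^2\theta\|_{L^\infty(\Omega)}+\|\delta^2D^3\theta\|_{L^\infty(\Omega)} .$$
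Write $\Phi=\mathrm{id}+\theta$, $F=D\Phi$ and $J=\det F$.

**Lemma 2.1.** If $\theta\in\Theta$ is real and $\|\theta\|_\Theta\le\frac12$, then $\Phi$ is a diffeomorphism of $\mathbb R^d$ with $\Phi(\Omega)=\Omega$, and $\delta/2\le\delta\circ\Phi\le2\delta$.

*Proof.* For $0\le s\le1$, the map $\Phi_s=\mathrm{id}+s\theta$ is a diffeomorphism of $\mathbb R^d$ that changes distances by a factor in $[\frac12,\frac32]$. Count $\Omega$ as a stratum of dimension $d$. We show by induction on $\dim S$ that $\Phi_s(S)=S$.

Vertices are fixed. Let $\Sigma$ be the union of the strata of dimension less than $\dim S$, so that $\Phi_s(\Sigma)=\Sigma$. For $y\in S$, the path $s\mapsto\Phi_s(y)$ lies in the affine hull of $S$. By injectivity it avoids $\Sigma\supset\overline S\setminus S$, so it stays in $S$. The set $\Phi_s(S)=\Phi_s(\overline S)\cap S$ is open and closed in $S$, and therefore equals $S$. ∎

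**Lemma 2.2.** Let $0<r\le1$, let $x\in\Omega$ with $\delta(x)\le r$, and put $B_x=B(x,\delta(x)/2)$. There is a linear map $\xi\mapsto\theta_{x,\xi}\in\Theta$, real for real $\xi$, such that
$$\theta_{x,\xi}=\xi\ \text{ on }B_x,\qquad \operatorname{supp}\theta_{x,\xi}\subset B(x,r),\qquad\|\theta_{x,\xi}\|_\Theta\le C(\Omega,r)\,|\xi|_x .$$

*Proof.* Order the strata $S_1,\dots,S_q$ so that $d_k=\operatorname{dist}(x,S_k)$ is nondecreasing. Then $d_1=\delta(x)$. Let $\pi_k$ be the orthogonal projection onto the vectors tangent to all of $S_1,\dots,S_k$. Thus $\pi_0=I$ and $\pi_q=0$.

Put $\xi_k=(\pi_{k-1}-\pi_k)\xi$, so that $\sum_k\xi_k=\xi$. Seminorms on $\mathbb C^d$ with the same kernel are equivalent, and there are finitely many sets of strata. Hence
$$|\xi_k|\le|\xi-\pi_k\xi|\le C\max_{i\le k}|\xi^\perp_{S_i}|\le Cd_k|\xi|_x .$$
Fix a real $\varphi\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,\frac12)$. Put $r_k=\min(d_k,r)$ and
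$$\theta_{x,\xi}(y)=\sum_k\varphi\big((y-x)/r_k\big)\,\xi_k .$$
The $k$-th term is tangent to $S_i$ for $i<k$ and vanishes on $S_i$ for $i\ge k$. On its support, $\delta\le d_1+r_k\le2r_k$. Its $\Theta$-norm is therefore at most $C|\xi_k|/r_k\le Cr^{-1}|\xi|_x$. Since $r_k\ge d_1$, the sum equals $\xi$ on $B_x$. ∎

The two lemmas, with $r=1$, give $c_0>0$ such that for $x\in\Omega$ and real $\xi$,
$$|\xi|_x\le c_0\quad\Longrightarrow\quad x+\xi\in\Omega\ \text{ and }\ \delta(x+\xi)\ge\tfrac12\delta(x).\tag{2.1}$$

**Holomorphic maps.** We complexify the function spaces and extend all pairings bilinearly. A map from a ball in a complex normed space into a Banach space is called *holomorphic* if it is bounded and holomorphic on every finite-dimensional slice. By Cauchy's estimates, such a map is Lipschitz on smaller balls, and a uniformly bounded family of such maps is holomorphic in the supremum norm. A holomorphic function of $\theta$ is determined by its values for real $\theta$.

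By Hardy's inequality, multiplication by a function $\mathsf m$ is bounded on $H^1_0$ and on every $L^q$, with norm at most
$$C\big(\|\mathsf m\|_\infty+\|\delta D\mathsf m\|_\infty\big).\tag{2.2}$$
In the norm (2.2), the functions $F^{\pm1}$ and $J^{\pm1}$ are holomorphic in small $\theta$. So is $g\circ\Phi$ for analytic $g$.

For small real $\theta$ define the pull-back
$$\theta^*v=v\circ\Phi\quad\text{for (L)},\qquad\theta^*v=JF^{-1}(v\circ\Phi)\quad\text{for (NS)}.$$
It is an isomorphism of $V$ and of $H$. For fixed $\theta$ and $v\in V$, the path $s\mapsto(s\theta)^*v$ is continuous in $V$.

**Definition.** $\mathcal D_\rho$ is the Banach space of those $v\in V$ for which $\theta\mapsto\theta^*v$ extends to a holomorphic map from $\{\|\theta\|_\Theta<\rho\}$ into $V$. The norm $\|v\|_\rho$ is the supremum norm of this extension. We always take $\rho\le\frac12$.

A function $g$ is *$(M,R)$-analytic at $x$* if it is real-analytic near $x$ and
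$$|\partial_{\xi_1}\cdots\partial_{\xi_n}g(x)|\le MR^nn!\prod_i|\xi_i|_x\qquad\text{for all }n\ge0\text{ and }\xi_i\in\mathbb C^d .$$

**Lemma 2.3.** Let $g\in L^2(\Omega)$. Suppose that the map $\xi\mapsto g(\cdot+\xi)\in L^2(B_x)$, defined for small real $\xi$, extends holomorphically to $\{|\xi|_x<\rho\}$ with bound $M$. Then $g$ is $(CM\delta(x)^{-d/2},R)$-analytic at $x$, where $C$ and $R$ depend only on $\rho$ and $d$.

Consequently, every $v\in\mathcal D_\rho$ is $(C\|v\|_\rho\,\delta(x)^{1-d/2},R)$-analytic at every $x\in\Omega$, with $C,R$ depending only on $\rho$ and $\Omega$.

*Proof.* The derivatives of the extension at $\xi=0$ are the distributional derivatives of $g$. Cauchy's estimate on a polydisc gives
$$\|\partial_{\xi_1}\cdots\partial_{\xi_n}g\|_{L^2(B_x)}\le M(n/\rho)^n\prod_i|\xi_i|_x .$$
Add up to $d$ further directions $\delta(x)e_i$, each of which has $|\cdot|_x$-norm at most $1$. Then apply the scaled Sobolev embedding on $B_x$ and the inequality $(n+d)^{n+d}\le C^{n+1}n!$. This bounds the derivatives uniformly on $B_x$ and proves the first claim.

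For the second claim, restrict $(\theta_{x,\xi})^*v$ to $B_x$. For real $\xi$ it equals $v(\cdot+\xi)$ there. Hardy's inequality bounds the $L^2(B_x)$ norm of its extension by $C\delta(x)\|v\|_\rho$. ∎

We need the implicit function theorem in the following form.

**Lemma 2.4.** Let $\mathcal F(z,\cdot)$ be a polynomial map of degree at most two between Banach spaces, with coefficients holomorphic in $z$. Suppose that $\mathcal F(0,y_0)=0$ and that $\mathcal L=\partial_y\mathcal F(0,y_0)$ is invertible. Then on some ball around $z=0$ there is a holomorphic solution $y(z)$ of $\mathcal F(z,y)=0$ with $y(0)=y_0$. For $z$ in this ball, every continuous path $(y_s)_{0\le s\le1}$ that starts at $y_0$ and satisfies $\mathcal F(sz,y_s)=0$ ends at $y(z)$.

*Proof.* For small $z$, the map $y\mapsto y-\mathcal L^{-1}\mathcal F(z,y)$ is a uniform contraction of a fixed closed ball around $y_0$ into its interior. Its iterates are holomorphic in $z$ and converge uniformly. By uniqueness of the fixed point, the set $\{s:y_s=y(sz)\}$ is open and closed. ∎

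## 3. Regularity

### 3.1 Steady flows

For (NS) put $G=J^{-1}F$. Then $v\circ\Phi=G\,\theta^*v$ for real $\theta$. If trial and test functions are both pulled back, the mass, viscous, convective and force terms become
$$\mathsf M_\theta=JG^\top G,\qquad\langle A_\theta w,v\rangle=\int_\Omega J\,\big(D(Gw)F^{-1}\big):\big(D(Gv)F^{-1}\big),$$
$$\mathcal B_\theta(v,w)=G^\top D(Gw)\,v,\qquad g_\theta=F^\top(g\circ\Phi).$$
These formulas make sense for small complex $\theta$. By (2.2) and $H^1_0\subset L^6$, the maps $A_\theta:V\to V'$ and $\mathcal B_\theta:V\times V\to L^{3/2}$ are holomorphic in $\theta$. We drop the subscript when $\theta=0$.

**Proposition 3.1.** Let $g$ be analytic and $\iota\in\{0,1\}$. Every real solution $v\in V$ of $\nu Av+\iota\mathcal B(v,v)=g$ lies in some $\mathcal D_\rho$.

*Proof.* For real $e\in V$ we have $(\mathcal B(v,e),e)=0$ and, for some $\Lambda$,
$$|(\mathcal B(e,v),e)|\le\|v\|_V\|e\|_{L^4}^2\le\tfrac\nu2\|e\|_V^2+\Lambda\|e\|^2 .$$
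Let $\Pi e=\sum_i(e,q_i)q_i$ be the $L^2$ projection onto vector polynomials of degree $\le n$. By Rellich's theorem we can choose $n$ so that $\Lambda\|e-\Pi e\|^2\le\frac\nu4\|e\|_V^2$ for all $e\in V$.

Add $\Lambda\Pi v$ to both sides of the equation. The new force $\tilde g=g+\Lambda\Pi v$ is analytic. For real $\theta$, the field $y=\theta^*v$ solves
$$\nu A_\theta y+\iota\mathcal B_\theta(y,y)+\Lambda\sum_i\big(y,(q_i)_\theta\big)(q_i)_\theta=\tilde g_\theta .$$
The linearization at $\theta=0$, $y=v$ is coercive with constant $\nu/4$. Apply Lemma 2.4. ∎

### 3.2 Evolution problems

**Proposition 3.2.** For (NS) and for (L) there is $\rho>0$ such that $u$ extends to a $\mathcal D_\rho$-valued complex-analytic function on
$$\mathcal O=\bigcup_{0<t\le T}\{\zeta\in\mathbb C:|\zeta-t|<\rho t\},\qquad\text{with }\ \|u(\zeta)\|_\rho\le C|\zeta|^{-1/2}.$$
Moreover, for $0<t\le T$,
$$\|u(t)\|_V\le Ct^{-\alpha},\tag{3.1}$$
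where $\alpha=0$ in case (I), $\alpha=\frac3{10}$ in case (II), and $\alpha=\frac38$ for (L).

Cauchy's estimate then gives
$$\|\partial_t^ku(t)\|_\rho\le C^{k+1}k!\,t^{-k-1/2}.\tag{3.2}$$
Together with Lemma 2.3, this **proves Theorem 2**.

*Proof of Proposition 3.2.* Write $z=(\tau,\theta)$ and $\lambda=1+\tau$. For $0<t\le T$ we shall construct $W(z;t)\in V$, holomorphic for $|\tau|,\|\theta\|_\Theta<\rho$, such that
$$\|W(z;t)\|_V\le Ct^{-1/2},\qquad W(z;t)=\theta^*u(\lambda t)\ \text{ for real }\theta\text{ and real }\tau\le0.\tag{3.3}$$

This implies the first assertion. Indeed, continuation in $\tau$ gives $W(\tau,\theta;t)=\theta^*W(\tau,0;t)$ for real $\theta$ and complex $\tau$. So $\zeta\mapsto W(\zeta/t-1,0;t)$ maps the disc $|\zeta-t|<\rho t$ holomorphically into $\mathcal D_\rho$, and it equals $u$ at the real points to the left of $t$. Hence $u$ is real-analytic on $(0,T)$, and each local map equals $u$ at all points of $(0,T)$ in its disc. The local maps therefore agree on overlaps.

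**Problem (L).** For real $\theta$ and $\tau\le0$, the function $y(t)=\theta^*u(\lambda t)$ solves
$$y'+\lambda\,\mathcal N_\theta(\lambda t)y=\lambda f(\lambda t,\Phi),\qquad y(0)=u_0\circ\Phi,$$
where
$$\langle\mathcal N_\theta(t)y,v\rangle=\int_\Omega J\,\mathsf a(t,\Phi)F^{-\top}\nabla y\cdot F^{-\top}\nabla(v/J)+\big(\mathsf b(t,\Phi)\cdot F^{-\top}\nabla y+\mathsf c(t,\Phi)y\big)v .$$
By (2.2), this initial value problem defines a holomorphic family of operators
$$L^2(0,T;V)\cap H^1(0,T;V')\to L^2(0,T;V')\times H,$$
with holomorphic right-hand sides. At $z=0$ the operator is invertible, by Lions' theorem. A Neumann series gives a holomorphic solution $W(z;\cdot)$ for small $z$.

The identity $t\,\partial_tW=\lambda\,\partial_\tau W$ holds in distributions for real $\theta$ and $\tau<0$, hence for all small $z$. After shrinking $\rho$, both $W$ and $t\,\partial_tW$ are therefore holomorphic with values in $L^2(0,T;V)$. The Sobolev inequality on $(t/2,t)$ gives (3.3).

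For (3.1), fix $t$ and put $v_0=\min(1,\delta/\sqrt t)\,u_0\in V$. Then $\|u_0-v_0\|^2+t\|v_0\|_V^2\le Ct^{1/2}$. The energy estimate for $u-v_0$ gives $\int_0^t\|u\|_V^2\le Ct^{1/2}$. Since $t\|u'\|_{L^2(t/2,t;V)}\le C$,
$$t\|u(t)\|_V^2\le2\int_{t/2}^t\|u\|_V^2+2t\int_{t/2}^t\|u\|_V\|u'\|_V\le Ct^{1/4}.$$

**Problem (NS).** Let $V^\gamma$ be the domain of $A^{\gamma/2}$ in $H$. For $0\le\gamma\le1$ we have $V^\gamma=[H,V]_\gamma\subset H^\gamma$. Take $\gamma=1$ in case (I) and $\gamma=\frac25$ in case (II), so that $\alpha=(1-\gamma)/2$. Put $\sigma=\frac12+\frac d{12}$. In all cases $2\alpha<1$ and $\alpha+\sigma<1$.

*Step 1: the deformed Stokes evolution.* Put $M_z=\lambda^{-1}\mathsf M_\theta$. For $\mu\neq0$ with $|\arg\mu|\le3\pi/4$, give $V$ the norm
$$\|v\|_{(\mu)}=\big(|\mu|\,\|v\|^2+\|v\|_V^2\big)^{1/2}.$$
By Lax–Milgram, $\mu+\nu A$ is an isomorphism from this space onto its dual, uniformly in $\mu$. The operator $\mu M_z+\nu A_\theta$ differs from it by $O(|\tau|+\|\theta\|_\Theta)$, also uniformly in $\mu$. So $\mathcal R_z(\mu)=(\mu M_z+\nu A_\theta)^{-1}$ is uniformly bounded in these norms and holomorphic in small $z$.

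We use the inequality $\|v\|_{L^3}\le C\|v\|^{1-d/6}\|v\|_V^{d/6}$ and the identity $\mu\mathcal R_zM_z=I-\nu\mathcal R_zA_\theta$. They give
$$\|\mathcal R_z\|_{L^{3/2}\to V}\le C|\mu|^{\sigma-1},\qquad\|\mathcal R_zM_z\|_{H\to V}\le C|\mu|^{-1/2},\qquad\|\mathcal R_zM_z\|_{V\to V}\le C|\mu|^{-1}.$$
Define $E_z(t)=\frac1{2\pi i}\int e^{\mu t}\mathcal R_z(\mu)\,d\mu$. The contour consists of the rays $\arg\mu=\pm3\pi/4$, $|\mu|\ge1/t$, joined by the arc of radius $1/t$ through the positive axis. Then, by interpolation for the second bound,
$$\|E_z(t)\|_{L^{3/2}\to V}\le Ct^{-\sigma},\qquad\|E_z(t)M_z\|_{V^\gamma\to V}\le Ct^{-\alpha}.\tag{3.4}$$
In the same way, $\|E_z(t)\|_{L^{3/2}\to H}\le Ct^{1/2-\sigma}$.

For real $z$, the forms $M_z$ and $A_\theta$ are symmetric and positive definite. Expansion in their joint eigenfunctions shows that the weak solution of $M_zy'+\nu A_\theta y=h$ is $y=E_zM_zy(0)+E_z*h$, where $*$ is convolution in time over $(0,t)$.

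*Step 2: the map $\theta\mapsto\theta^*u_0$ extends holomorphically into $V^\gamma$.* In case (I) this is Proposition 3.1.

In case (II) we first show that $\mathbb P:H^\gamma\to V^\gamma$ is bounded. Let $w\in H^\gamma$. By (F3), $\mathbb Pw=\operatorname{curl}\psi+h$, where $\psi\in H^1_0$ and $h$ lies in a finite-dimensional space of smooth fields in $V$. Then $-\Delta\psi=\operatorname{curl}(w-h)\in H^{\gamma-1}$. By (F1) and (F2), $\psi\in[H^1_0,H^2_0]_\gamma$. Hence $\operatorname{curl}\psi\in[H,V]_\gamma$, and all these maps are bounded.

For real $\theta$, the equation $u_0=\mathbb Pg$ transforms into $\mathbb P\mathsf M_\theta\,\theta^*u_0=\mathbb Pg_\theta$. By interpolation, the multipliers (2.2) act on $H^\gamma=[L^2,H^1_0]_\gamma$, and this space contains the constants. So $g_\theta$ is holomorphic in $H^\gamma$, and $\mathbb P\mathsf M_\theta$ is a holomorphic perturbation of the identity of $V^\gamma$. Inverting it gives the extension.

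*Step 3: $t^\alpha u(t)$ is continuous from $[0,T]$ to $V$.* If $d=3$, then $\mathcal B(u,u)\in L^\infty(0,T;L^{3/2})$, and the claim follows from Step 1 with $z=0$.

Let $d=2$ and $u_0\in V$. Test the spectral Galerkin approximations with $A^{3/4}u$ and use
$$|(\mathcal B(u,u),A^{3/4}u)|\le\|u\|_{L^8}\|u\|_V\|A^{3/4}u\|_{L^{8/3}}\le C\|u\|_{V^{3/4}}\|u\|_V\|u\|_{V^{7/4}} .$$
The energy bound and Gronwall's lemma give $u\in L^\infty(V^{3/4})\cap L^2(V^{7/4})\subset L^8(V)$. Thus $\mathcal B(u,u)\in L^4(0,T;L^{3/2})$. Since $t^{-\sigma}\in L^{4/3}(0,T)$, Step 1 gives $u\in C([0,T];V)$.

In case (II), $t^\alpha E_0(t)u_0\to0$ in $V$ as $t\to0$, by (3.4) and density. By (3.4) again, the map
$$y\mapsto E_0u_0+E_0*(f-\mathcal B(y,y))$$
is a contraction on a ball of functions with $t^\alpha y\in C([0,t'];V)$, if $t'$ is small. Its fixed point is a weak solution in $L^2(V)\cap L^\infty(H)$, so it equals $u$. From time $t'$ on, the previous paragraph applies. This completes Step 3 and proves (3.1).

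*Step 4: the nonlinear equation.* Let $X$ be the space of continuous maps $y:(0,T]\to V$ with finite norm $\sup t^\alpha\|y(t)\|_V$. Put $f_z(t)=F^\top f(\lambda t,\Phi)$ and
$$\mathcal F(z,y)=y-E_zM_z\,\theta^*u_0-E_z*\big(f_z-\mathcal B_\theta(y,y)\big).$$
By (3.4) and Step 2, this is a quadratic map $X\to X$ with holomorphic coefficients. For real $\theta$ and $\tau\le0$ it vanishes at $y=\theta^*u(\lambda\,\cdot)$. By Step 3, this $y$ varies continuously in $X$ along the ray $s\mapsto sz$.

The linearization at $(0,u)$ is $I+\mathcal T$, where $\mathcal Te=E_0*(\mathcal B(u,e)+\mathcal B(e,u))$. Use the equivalent norm $\sup e^{-\kappa t}t^\alpha\|y(t)\|_V$ and put $\epsilon=(1-\alpha-\sigma)/2$. Since $e^{-x}\le x^{-\epsilon}$,
$$\|\mathcal T\|\le C\sup_{t\le T}\;t^\alpha\int_0^te^{-\kappa(t-s)}(t-s)^{-\sigma}s^{-2\alpha}\,ds\le C(T/\kappa)^{\epsilon}.$$
For large $\kappa$ this is less than $1$, so $I+\mathcal T$ is invertible whatever the size of $u$. Lemma 2.4 gives (3.3). ∎

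## 4. Approximation in space

For $\epsilon>0$ put $[g]_{k,\epsilon}=\sum_{i=0}^k\|\delta^{i-k-\epsilon}D^ig\|$. This section proves the following.

**Proposition 4.1.** Let $v\in\mathcal D_\rho$ be real. With $C$ and $b$ independent of $v$ and $p$:

- (a) in the scalar case, $\operatorname{dist}_V(v,V_p)\le Ce^{-bp}\big(\|v\|_\rho+[v]_{1,\epsilon}\big)$;
- (b) in the divergence-free case, $\operatorname{dist}_V(v,V_p)\le Ce^{-bp}\big(\|v\|_\rho+\|v\|_{H^{5/4}}\big)$.

We build the approximant on $\mathcal M_L$, where $L$ is a small fraction of $p$. Fixed negative powers of $\eta=2^{-L}$ are then harmless.

### 4.1 A partition of unity

For $a\in\mathcal Z_L$, let $\beta_a$ be the $C^1$ piecewise cubic on $[-1,1]$ with value $1$ at $a$, value $0$ at the other points of $\mathcal Z_L$, and derivative $0$ at all of them. Its support $\Delta_a$ is an interval, and
$$|\Delta_a|\le3\max(|s|,\eta)\qquad\text{for all }s\in\Delta_a.\tag{4.1}$$
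For $\mathbf a\in\mathcal Z_L^m$ define a function and a convex *patch* by
$$\chi_{\mathbf a}=\prod_j\beta_{a_j}\circ\ell_j,\qquad P_{\mathbf a}=\{x\in\mathbb R^d:\ell_j(x)\in\Delta_{a_j}\text{ for all }j\}.$$
The $\chi_{\mathbf a}$ form a $C^1$ partition of unity on $\Omega$, with $\operatorname{supp}\chi_{\mathbf a}\subset P_{\mathbf a}$. They are polynomials of degree $\le3m$ on each cell of $\mathcal M_L$, and $|D^i\chi_{\mathbf a}|\le C\eta^{-i}$ for $i\le2$. Each point lies in at most $3^m$ patches.

**Lemma 4.2.** There are $C_1,K\ge1$, independent of $L$, with the following property. If a patch $P$ contains a point of $\Omega$ where $\delta\ge K\eta$, then
$$P\subset\Omega,\qquad\min_P\delta\ge\eta,\qquad\max_P\delta\le K\min_P\delta,\qquad|y-y'|_x\le C_1\ \text{ for }x,y,y'\in P .$$

*Proof.* Let $x,y,y'\in P$ with $x\in\Omega$ and $\delta(x)\ge\eta$. Let the affine hull of a stratum $S$ be $\{\ell_j=0:j\in\mathcal J\}$. By (4.1),
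$$|(y-y')_S^\perp|\le C\max_{j\in\mathcal J}|\ell_j(y)-\ell_j(y')|\le C\max_{j\in\mathcal J}\max(|\ell_j(x)|,\eta)\le C_1\operatorname{dist}(x,S).$$
Thus $|y-y'|_x\le C_1$.

Put $n=\lceil C_1/c_0\rceil$ and $K=2^n$. Walk from the given point to any point of $P$ in $n$ equal steps. By induction, (2.1) applies at each step, so we stay in $\Omega$ and $\delta$ at most halves. Hence $P\subset\Omega$ and $\delta\ge\eta$ on $P$. The same walk between any two points of $P$ now gives the ratio bound. ∎

Call these patches *interior*, and let $\chi^L$ be the sum of their functions $\chi_{\mathbf a}$. Then $\chi^L=1$ where $\delta\ge K\eta$, and $\chi^L=0$ where $\delta<\eta$. By Leibniz' rule,
$$\|(1-\chi^L)g\|_{H^k}\le C\eta^\epsilon[g]_{k,\epsilon},\qquad k=1,2.\tag{4.2}$$

**Lemma 4.3.** Let $g$ be real and $(M,R)$-analytic at every point of an interior patch $P$. For every $n$ there is a polynomial $q$ of degree $\le n$ such that
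$$|D^i(g-q)|\le CM\eta^{-i}e^{-bn}\quad\text{on }P,\qquad i\le2 .$$
The constants depend only on $R$ and $\Omega$.

*Proof.* Let $\mathsf n$ be the norm whose unit ball is the convex hull of $(P-P)\cup\overline B(0,\eta)$. By Lemma 4.2, $|\xi|_x\le C_1\mathsf n(\xi)$ for $x\in P$. John's theorem gives a linear map $\mathsf T$ with $|\mathsf T\xi|\le\mathsf n(\xi)\le\sqrt d\,|\mathsf T\xi|$. Then $\|\mathsf T\|\le1/\eta$, and $P'=\mathsf TP$ has diameter at most $1$. After a translation we may assume $0\in P'$.

At each point of $P'$, the Taylor series of $g\circ\mathsf T^{-1}$ converges and is bounded by $2M$ on a complex ball of radius $r_0=r_0(R,\Omega)$. If two such balls meet, both series equal $g\circ\mathsf T^{-1}$ at real points near the midpoint of the centres, by continuation along the segment between them. So the series define one holomorphic function on the complex $r_0$-neighbourhood of $P'$.

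Fix a grid in $\mathbb C^d$ of closed cubes of diameter $r_0/4$. Let $\mathcal K$ be the convex hull of the cubes that meet the $r_0/4$-neighbourhood of $P'$. It lies within distance $r_0/2$ of $P'$. Apply (F4), taking for $\mathcal U$ the open $r_0/2$-neighbourhood of $\mathcal K$. Only finitely many sets $\mathcal K$ can occur, so the constants are uniform.

Cauchy's estimates bound the derivatives of the error on $P'$. Take real parts and transform back. ∎

Suppose now that $\Omega'\subset\Omega$ is open and that $g$ is $(M,R)$-analytic on all interior patches meeting $\Omega'$. Sum over these patches to define $g_n=\sum\chi_{\mathbf a}q_{\mathbf a}$, with $q_{\mathbf a}$ from Lemma 4.3. Then $g_n$ is $C^1$, compactly supported in $\Omega$, and piecewise polynomial of degree $\le n+3m$ on $\mathcal M_L$. It satisfies
$$\|\chi^Lg-g_n\|_{H^2(\Omega')}\le CM\eta^{-2}e^{-bn}.\tag{4.3}$$

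*Proof of Proposition 4.1(a).* By Lemma 2.3 we can use (4.3) with $\Omega'=\Omega$ and $M=C\eta^{-d}\|v\|_\rho$. With (4.2) this gives
$$\|v-v_n\|_V\le C\eta^\epsilon[v]_{1,\epsilon}+C\eta^{-d-2}e^{-bn}\|v\|_\rho .$$
Take $n=p-3m$ and $L=\lfloor\kappa p\rfloor$, with $\kappa\in(0,1)$ small. Then $v_n\in V_p$, and both terms decay exponentially in $p$. For the finitely many small $p$, use the approximant $0$. ∎

### 4.2 Decay at the boundary

**Lemma 4.4.** Let $k\ge1$ and let $\mathsf a$ be bounded and uniformly positive definite. Suppose $\phi\in H^k_0$ satisfies
$$(\mathsf aD^k\phi,D^k\varphi)=(g_1,D^k\varphi)+(g_0,\varphi)\qquad\text{for all }\varphi\in H^k_0 .$$
Then $[\phi]_{k,\epsilon}\le C(\|\delta^{-\epsilon}g_1\|+\|g_0\|)$ for $0<\epsilon\le\epsilon_0$. Here $\epsilon_0$ and $C$ depend only on $k$, $\Omega$ and the bounds for $\mathsf a$.

*Proof.* Let $\tilde\delta\simeq\delta$ be a regularized distance, so that $|D^j\tilde\delta|\le C_j\delta^{1-j}$. For $s>0$ put $\varpi=(\tilde\delta+s)^{-\epsilon}$. Then, uniformly in $s$,
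$$|D^j\varpi^{\pm1}|\le C\epsilon\,\varpi^{\pm1}\delta^{-j},\qquad1\le j\le k .$$
Let $y=\varpi\phi$. By Leibniz' rule and Hardy's inequality, $y$ and $\varpi y$ lie in $H^k_0$, and
$$\varpi D^k\phi=D^ky+R_1,\qquad\varpi^{-1}D^k(\varpi y)=D^ky+R_2,\qquad\|R_i\|\le C\epsilon\|D^ky\| .$$
Test the equation with $\varphi=\varpi y$, and note that $\|\varpi y\|\le C\|D^ky\|$. For small $\epsilon$ we obtain $\|D^ky\|\le C(\|\delta^{-\epsilon}g_1\|+\|g_0\|)$. Leibniz' rule and Hardy's inequality also give $\|\delta^{i-k}\varpi D^i\phi\|\le C\|D^ky\|$ for $i\le k$. Let $s\to0$. ∎

### 4.3 Divergence-free approximation

Let $Z=H^2_0(\Omega)$ if $d=2$ and $Z=H^2_0(\Omega)^3$ if $d=3$. By (F3), the range of $\operatorname{curl}:Z\to V$ has finite codimension, and is therefore closed. By density, it has a complement $\mathcal H$ in $V$ that consists of smooth compactly supported fields. Fix $r\in(0,1]$ such that all these fields are supported in $\{\delta>2r\}$.

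Normalize $\|v\|_\rho+\|v\|_{H^{5/4}}=1$, and let $h\in\mathcal H$ be such that $v-h\in\operatorname{curl}Z$.

**Lemma 4.5.** There is $\psi\in Z$ with $\operatorname{curl}\psi=v-h$ and $[\psi]_{2,\epsilon}\le C$ that is $(C\delta(x)^{-d/2},R)$-analytic at every $x$ with $\delta(x)\le r$. The constants $\epsilon,C,R>0$ depend only on $\rho$ and $\Omega$.

*Proof.* Let $Z_0$ be the kernel of curl in $Z$. Define $\psi$ by
$$\operatorname{curl}\psi=v-h,\qquad(D^2\psi,D^2\varphi)=0\quad\text{for all }\varphi\in Z_0.\tag{4.4}$$

*Decay.* By (F1), (F3) and the open mapping theorem, $v-h=\operatorname{curl}\psi_0$ for some $\psi_0\in H_0^{9/4}$ of norm at most $C$. Hardy's inequality gives $[\psi_0]_{2,1/4}\le C$. If $d=2$, then $Z_0=0$ and $\psi=\psi_0$.

If $d=3$, apply (F3) to $\psi-\psi_0$ and absorb the smooth finite-dimensional part into $\psi_0$. Then $\psi=\psi_0+\nabla\phi$ with $\phi\in H^3_0$. Testing (4.4) with gradients gives
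$$(D^3\phi,D^3\varphi)=-(D^2\psi_0,D^3\varphi)\qquad\text{for all }\varphi\in H^3_0 .$$
Lemma 4.4 yields $[\phi]_{3,\epsilon}\le C$ for some $\epsilon\le\frac14$, and hence $[\psi]_{2,\epsilon}\le C$.

*Analyticity.* Consider only those $\theta\in\Theta$ that vanish on $\{x\in\Omega:\delta>2r\}$. For small real $\theta$ of this kind, $\theta^*h=h$. Put $\theta^\sharp\varphi=\mathsf F^\top(\varphi\circ\Phi)$, where $\mathsf F=F$ if $d=3$ and $\mathsf F=1$ if $d=2$. This is an isomorphism of $Z$ with $\operatorname{curl}\theta^\sharp=\theta^*\operatorname{curl}$, so it preserves $Z_0$. By (4.4), $y=\theta^\sharp\psi$ solves
$$\operatorname{curl}y=\theta^*v-h,\qquad c_\theta(y,\varphi):=\int_\Omega J\,\nabla_\theta^2(\mathsf F^{-\top}y):\nabla_\theta^2(\mathsf F^{-\top}\varphi)=0\quad(\varphi\in Z_0),$$
where $\nabla_\theta=F^{-\top}\nabla$.

In $\nabla_\theta^2(\mathsf F^{-\top}y)$, the coefficient of $D^iy$ is $\delta^{i-2}$ times a function that is holomorphic in $\theta$ with values in $L^\infty$. By Hardy's inequality, $c_\theta$ is a holomorphic family of bounded forms on $Z$. The map
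$$Z\to\operatorname{curl}Z\times Z_0',\qquad y\mapsto\big(\operatorname{curl}y,\;c_\theta(y,\cdot)\big),$$
is invertible at $\theta=0$, and hence for small complex $\theta$. The extension of $\theta^*v-h$ takes values in the closed subspace $\operatorname{curl}Z$, because it does so for real $\theta$.

Thus $\theta^\sharp\psi$ extends holomorphically, with bound $C$, to a ball whose radius depends only on $\rho$ and $\Omega$. Insert the fields $\theta_{x,\xi}$ of Lemma 2.2 and apply Lemma 2.3. ∎

*Proof of Proposition 4.1(b).* The field $h$ is not analytic, so in the interior we use a second potential. Extend $v$ by zero and let $\Psi$ be the curl of its Newtonian potential. Then
$$\operatorname{curl}\Psi=v,\qquad-\Delta\Psi=\operatorname{curl}v,\qquad\|\Psi\|\le C .$$
By Lemma 2.3 and the interior analytic estimates for Poisson's equation, $\Psi$ is $(C,R)$-analytic on each fixed compact subset of $\Omega$. The difference $\vartheta=\Psi-\psi$ is curl-free on $\{\delta<2r\}$.

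Fix $L_0$ with $K^22^{-L_0}<r$, and put
$$\omega=\chi^{L_0},\qquad\Omega_1=\{x\in\Omega:\delta<r/K\},\qquad\Omega_2=\{x\in\Omega:\delta>2^{-L_0-1}\}.$$
Relative to $\Omega$, the supports of $1-\omega$, $\omega$ and $\nabla\omega$ lie in $\Omega_1$, $\Omega_2$ and $\Omega_1\cap\Omega_2$ respectively. Since $(1-\omega)h=0$,
$$v=\operatorname{curl}\big(\omega\Psi+(1-\omega)\psi\big)-\nabla\omega\times\vartheta.\tag{4.5}$$
For $d=2$, the product $\nabla\omega\times\vartheta$ means $\vartheta\operatorname{curl}\omega$.

Take $L\ge L_0$ so large that $K\eta\le2^{-L_0-1}$. Then every patch that meets $\Omega_2$ is interior. By Lemma 4.2, these patches lie in a fixed compact subset of $\Omega$, and the interior patches that meet $\Omega_1$ lie in $\{\delta<r\}$. So (4.2) and (4.3) give approximants with
$$\|\psi-\psi_n\|_{H^2(\Omega_1)}+\|\Psi-\Psi_n\|_{H^2(\Omega_2)}\le C\eta^\epsilon+C\eta^{-d-2}e^{-bn}.$$

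It remains to approximate $\vartheta$ on $\Omega_1\cap\Omega_2$ by a curl-free field. If $d=2$, then $\vartheta$ is locally constant there, and we put $\vartheta_n=\vartheta$.

Let $d=3$. Near each patch $P_{\mathbf a}$ that meets $\Omega_1\cap\Omega_2$, write $\vartheta=\nabla\phi_{\mathbf a}$, with $\phi_{\mathbf a}$ vanishing at one point of the patch. This is possible because patches are convex. Since $|\xi|\le|\xi|_x$, the function $\phi_{\mathbf a}$ is $(C,R)$-analytic on $P_{\mathbf a}$. Take $q_{\mathbf a}$ from Lemma 4.3 and set
$$\vartheta_n=\vartheta-\nabla\sum_{\mathbf a}\chi_{\mathbf a}(\phi_{\mathbf a}-q_{\mathbf a}).$$
On $\Omega_1\cap\Omega_2$ this field is continuous and curl-free, and $\|\vartheta-\vartheta_n\|_{H^1(\Omega_1\cap\Omega_2)}\le C\eta^{-2}e^{-bn}$.

Consider a cell of $\mathcal M_L$ on which $\nabla\omega\not\equiv0$. It lies in $\Omega_1\cap\Omega_2$, and in every patch whose $\chi_{\mathbf a}$ does not vanish on it. On this cell, $\phi_{\mathbf a}=\phi+c_{\mathbf a}$ for a single primitive $\phi$ and constants $c_{\mathbf a}$. Since $\sum\chi_{\mathbf a}=1$, we get $\vartheta_n=\nabla\sum\chi_{\mathbf a}(q_{\mathbf a}-c_{\mathbf a})$ there, which is a polynomial.

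In both dimensions, define $v_n$ by (4.5) with $\Psi_n,\psi_n,\vartheta_n$ in place of $\Psi,\psi,\vartheta$. It is continuous, compactly supported, divergence-free, and piecewise polynomial of degree $\le n+6m$ on $\mathcal M_L$. Since $\omega\in W^{2,\infty}$ is fixed,
$$\|v-v_n\|_V\le C\eta^\epsilon+C\eta^{-d-2}e^{-bn}.$$
Take $n=p-6m$ and $L=\lfloor\kappa p\rfloor$, and conclude as in part (a). ∎

### 4.4 Consequences

**Proof of Theorem 3.** The pointwise bounds follow from Proposition 3.1 and Lemma 2.3. Since $\mathcal B(v,v)\in L^{3/2}\subset H^{-3/4}$, (F2) gives $v\in H^{5/4}$. Proposition 4.1(b) then gives the approximation rate.

Let $C_\Omega$ be the norm of the trilinear form on $V$. The small-data condition for the force $g$ is $C_\Omega\|g\|_{V'}<\nu^2$, and it implies $C_\Omega\|v\|_V<\nu$. Let $w\in V_p$ be the best approximation of $v$, and let $w+e$ be a Galerkin solution. Then
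$$(\nu-C_\Omega\|w\|_V)\|e\|_V^2\le\langle\mathcal N(w+e)-\mathcal N(w),e\rangle=\langle\mathcal N(v)-\mathcal N(w),e\rangle\le C\|v-w\|_V\|e\|_V .$$
Since $\|w\|_V\le\|v\|_V$, the last claim follows. ∎

For both evolution problems we obtain
$$\operatorname{dist}_V(u(t),V_p)\le Ct^{-3/2}e^{-bp},\qquad0<t\le T.\tag{4.6}$$
Indeed, (3.2) gives $\|u(t)\|_\rho\le Ct^{-1/2}$ and $\|u'(t)\|_V\le Ct^{-3/2}$. For (NS), apply (F2) to $\nu Au=f-u'-\mathcal B(u,u)$ to get $\|u(t)\|_{H^{5/4}}\le Ct^{-3/2}$. For (L), apply Lemma 4.4 with $k=1$ and $g_0=f-u'-\mathsf b\cdot\nabla u-\mathsf cu$ to get $[u(t)]_{1,\epsilon}\le Ct^{-3/2}$. Proposition 4.1 now gives (4.6).

## 5. Proof of Theorem 1

We use three standard properties of $\mathcal N$:
$$\|\mathcal N(t,v)-\mathcal N(t,w)\|_{V'}\le C(1+\|v\|_V+\|w\|_V)\|v-w\|_V,\tag{5.1}$$
$$\|\mathcal N(t,v)\|_{V'}\le C\|v\|_V,\tag{5.2}$$
$$\langle\mathcal N(t,w+e)-\mathcal N(t,w),e\rangle\ge c\|e\|_V^2-\tfrac12\Lambda(w)\|e\|^2 .\tag{5.3}$$
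For (L), $\Lambda$ is a constant. For (NS), $\Lambda(w)=C\|w\|_V^{4/(4-d)}$, and the constant in (5.2) depends on a bound for $\|v\|$ if $d=2$ and for $\|v\|_V$ if $d=3$. These properties follow from $(\mathcal B(v,e),e)=0$ and $\|e\|_{L^4}^2\le C\|e\|^{2-d/2}\|e\|_V^{d/2}$. Recall that $\alpha<\frac12$ always, and that $\alpha=0$ for (NS) with $d=3$.

By (3.1) and (5.2), $\|u'(t)\|_{V'}\le Ct^{-\alpha}$. Using $\|v\|^2\le\|v\|_{V'}\|v\|_V$, we get $\|u(t)-u(t/2)\|^2\le Ct^{1-2\alpha}$. Summing over dyadic times gives
$$\|u(t)-u_0\|\le Ct^{1/2-\alpha}.\tag{5.4}$$

**A comparison function.** Let $t_*=2^{-\lceil\kappa p\rceil}T$, with $\kappa\in(0,1)$ chosen below. This is a node of the time mesh. On each dyadic interval $[s,2s]\subset[t_*,T]$, let $\tilde u$ be the Chebyshev–Lobatto interpolant of $u$ of degree $p$. By Proposition 3.2, $u$ is holomorphic and bounded by $Cs^{-1/2}$ in the $\rho s$-neighbourhood of this interval. Hence
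$$\|u-\tilde u\|_V+\|(u-\tilde u)'\|_V\le Cs^{-3/2}e^{-bp}\qquad\text{on }[s,2s].$$

Let $\Pi_p$ be the $V$-orthogonal projection onto $V_p$. Put $w=\Pi_p\tilde u$ on $[t_*,T]$ and $w=w(t_*)$ on $[0,t_*]$. Then $w$ is continuous in time and belongs to the discrete space.

By (4.6), the polynomial $\tilde u-w=(I-\Pi_p)\tilde u$ is bounded in $V$ by $Cs^{-3/2}e^{-bp}$ on $[s,2s]$. Markov's inequality bounds its derivative by $2p^2/s$ times this. If $\kappa$ is small enough, we obtain
$$\|u-w\|_V+\|(u-w)'\|_V\le Cp^2t_*^{-5/2}e^{-bp}\le Ct_*\qquad\text{on }[t_*,T].$$
In particular $\|w(t)\|\le C$ and $\|w(t)\|_V\le C\max(t,t_*)^{-\alpha}$ on $[0,T]$. Together with (3.1) and (5.4), this gives
$$\sup_{0\le t\le T}\|u-w\|^2+\int_0^T\|u-w\|_V^2\le Ct_*^{1-2\alpha}.\tag{5.5}$$

Let $\mathsf r=f-w'-\mathcal N(t,w)$ be the residual. Before $t_*$, (5.2) gives $\|\mathsf r\|_{V'}\le Ct_*^{-\alpha}$. After $t_*$, (5.1) gives $\|\mathsf r\|_{V'}\le Ct_*^{1-\alpha}$. These bounds are pointwise in time and the quadrature weights are positive, so
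$$\sum_n\mathsf R_n\le Ct_*^{1-2\alpha},\qquad\text{where }\mathsf R_n=c^{-1}Q_n\big[\|\mathsf r\|_{V'}^2\big].\tag{5.6}$$

Let $k_n=|I_n|$ and $\Lambda_n=\sup_{I_n}\Lambda(w)$. We have $t_1\le t_*$, and $t_{n-1}\ge t_n/2$ for $n\ge2$. Therefore $\Lambda_n\le Ct_n^{-2\alpha}$. Since $k_n\le\min(t_n,T/p)$,
$$\sum_nk_n\Lambda_n\le C,\qquad\max_nk_n\Lambda_n\le Cp^{2\alpha-1}\le\tfrac12\quad\text{for }p\ge p_0.\tag{5.7}$$

**Stability, uniformly in $p$.** Let $U$ be any solution of (1.1). Put $e=U-w$ and $e_0^-=u_0-w(0)$. Then
$$Q_n\big[\langle e'+\mathcal N(t,w+e)-\mathcal N(t,w)-\mathsf r,\,v\rangle\big]+(e^+_{n-1}-e^-_{n-1},\,v^+_{n-1})=0 .$$

Let $\varphi:\overline{I_n}\to[0,1]$ be affine with $\varphi(t_{n-1})=1$. Choose for $v$ the polynomial that interpolates $\varphi e$ at the quadrature nodes. The left endpoint is a node, so $v^+_{n-1}=e^+_{n-1}$. The function $\varphi\,(e',e)$ has degree at most $2p$, so $Q_n$ integrates it exactly.

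Write $\mathsf E_n=\|e_n^-\|^2$ and $\mathsf H_n=\int_{I_n}\|e\|^2$. Integrate by parts, discard the squared jump, and use (5.3) and Young's inequality at each node. This gives
$$\varphi(t_n)\mathsf E_n-\varphi'\,\mathsf H_n+c\,Q_n\big[\varphi\|e\|_V^2\big]\le\mathsf E_{n-1}+\Lambda_n\mathsf H_n+\mathsf R_n .$$
The choice $\varphi=(t_n-t)/k_n$ and (5.7) yield
$$\mathsf H_n\le2k_n(\mathsf E_{n-1}+\mathsf R_n).\tag{5.8}$$
The choice $\varphi=1$ then yields
$$\mathsf E_n+c\int_{I_n}\|e\|_V^2\le(1+2k_n\Lambda_n)(\mathsf E_{n-1}+\mathsf R_n).$$
By the discrete Gronwall lemma and (5.5)–(5.7),
$$\max_n\mathsf E_n+\int_0^T\|e\|_V^2\le Ct_*^{1-2\alpha}.$$

Expansion in Legendre polynomials gives $\sup_{I_n}\|e\|^2\le(p+1)^2\mathsf H_n/k_n$. By (5.8), this is at most $Cp^2t_*^{1-2\alpha}$. Adding (5.5), we conclude that
$$\|u-U\|_{L^\infty(0,T;L^2)}+\|u-U\|_{L^2(0,T;V)}\le Cp\,2^{-\kappa(1/2-\alpha)p}.$$
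Since $N\le Cp^{2d+2}$, this is the claimed bound.

**Existence.** For (L), each time step is a square linear system. The argument for (5.8) with zero data shows that it is injective when $p\ge p_0$.

For (NS), take $v=U$ in (1.1). The convective term vanishes at every node, and the left-hand side becomes
$$\tfrac12\|U_n^-\|^2+\tfrac12\|U^+_{n-1}\|^2+\nu\int_{I_n}\|U\|_V^2-Q_n[(f,U)]-(U^-_{n-1},U^+_{n-1}).$$
This is positive on large spheres, so Brouwer's theorem gives a solution. ∎
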